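\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\kk}{\boldsymbol k}
\newcommand{\bA}{\mathbf A}
\newcommand{\bP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_{\rm m}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Generic hypersurfaces]
{Generic hypersurfaces:\\ rational parametrization\\ with a degree bound independent of dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geqslant4$ and $d\geqslant868$ be coprime integers. Over an arbitrary field of characteristic zero we prove two statements.

(1) The moduli space of hypersurfaces of degree $d$ in $\bP^{n-1}$ is rational.

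(2) There is a family of forms of degree $d$ in $n$ variables, depending rationally on free parameters, that contains exactly one member equivalent to any given generic form.

The bound on $d$ does not depend on $n$, and $d$ may be odd or even. For $n\geqslant2391$ the bound can be lowered to $142$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\kk$ is a field of characteristic zero and $E$ is a vector space over $\kk$ of dimension $n$. We put
\[
G:=\GL(E),\qquad V_d:=S^dE,\qquad N_d:=\dim V_d=\binom{n+d-1}{d}.
\]
The field $\kk(V_d)^G$ is the function field of the moduli space of hypersurfaces of degree $d$ in $\bP^{n-1}$. The image of $G$ in $\GL(V_d)$ is $H:=G/\mu_d$.

Popov \cite{Po} showed that generic $n$-dimensional algebras have normal forms and can be parametrized by algebraically independent invariants. The normal forms exist because $G$ is special in the sense of Serre. The parametrization comes from splitting the space of structure constants into two summands: one carries a generically free action, and the other is large enough to turn stable rationality into rationality.

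An irreducible module has no such splitting, and there rationality is a long-standing problem. The basic case is $V_d$. It is conjectured that $\kk(V_d)^G$ is always rational; see \cite[p.~162]{Do}. To our knowledge, the literature contains the following results, of which (b)--(d) are over $\mathbb C$.
\begin{enumerate}[\rm(a)]
\item If $\gcd(n,d)=1$, then $H$ is special and $\kk(V_d)^G$ is stably rational; see \cite{Bog}, \cite{LS}.
\item For $n=2$ the field is rational for every $d$; see \cite{Ka}, \cite{BK}.
\item For $n=3$ it is rational for every $d\geqslant49$ and for many smaller $d$. This is the outcome of work of Shepherd-Barron, Katsylo, B\"ohning, von Bothmer and Kr\"oker; see \cite{SB}, \cite{BB}, \cite{BBK}.
\item For $n\geqslant4$, the accounts in \cite{BB} and \cite{Bo} list only the degrees $d\leqslant2$ and cubic surfaces.
\end{enumerate}
B\"ohning and von Bothmer \cite[Sect.~1]{BB} raise the problem of treating all $n$ with $d$ large compared to $n$. They also observe that the available techniques seem to force $d$ to be large.

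We show that in the coprime case $d$ need not grow with $n$ at all. For $n\geqslant3$ define
\begin{equation}\label{fn}
f(n):=\min\{f\mid N_f\geqslant80\,nN_4\},\qquad d(n):=22f(n)+10.
\end{equation}

\begin{theorem}[Rationality]\label{rat}
Let $n\geqslant3$, $\gcd(n,d)=1$, and $d\geqslant d(n)$. Then $\kk(V_d)^G$ is a purely transcendental extension of $\kk$ of transcendence degree $N_d-n^2$. Moreover, $d(n)\leqslant868$ for all $n\geqslant4$, and $d(n)\leqslant142$ for all $n\geqslant2391$.
\end{theorem}

Together with (b) and (c), this gives

\begin{corollary}\label{all}
Let $n\geqslant2$ and $\gcd(n,d)=1$. The moduli space of complex hypersurfaces of degree $d$ in $\bP^{n-1}$ is rational whenever $d\geqslant868$. It is also rational for all but finitely many such pairs $(n,d)$ with $d\geqslant142$.
\end{corollary}

In particular, each fixed $d\geqslant142$ gives rational moduli spaces of Fano hypersurfaces of arbitrarily large dimension. The parameters can be realized by normal forms:

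\begin{theorem}[Normal forms]\label{nf}
Under the assumptions of Theorem {\rm\ref{rat}}, there are a dense open subset $A\subset\bA^{N_d-n^2}$ and a morphism $\nu\colon A\to V_d$ such that
\[
H\times A\to V_d,\qquad(h,a)\mapsto h\cdot\nu(a),
\]
is an open embedding.
\end{theorem}

\begin{corollary}\label{mod}
Under the assumptions of Theorem {\rm\ref{rat}}, the following fields are rational over $\kk$:
\begin{enumerate}[\rm(i)]
\item $\kk(M)^{\SL(E)}$, for every $\SL(E)$-module $M$ containing $V_d$ or $V_d^*$;
\item the fields of $G$-invariants of $E^{\otimes(d+1)}\otimes E^*$ and $S^{d+1}E\otimes E^*$, which parametrize generic $(d+1)$-ary algebras and generic commutative $(d+1)$-ary algebras.
\end{enumerate}
\end{corollary}

These results do not settle the whole conjecture. They say nothing about small degrees or about pairs with $\gcd(n,d)>1$. The case $n\mid d$ is tied to the problem of matrix invariants. We have not optimized the constants.

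The proofs rest on the construction of one covariant. In coordinates $x_1,\dots,x_n$ on $E$, consider the differential operators
\[
P=\sum_{i,j}a_{ij}(x)\,\partial_i\partial_j,\qquad a_{ij}=a_{ji}\ \text{quadratic forms}.
\]
They form a $\PGL(E)$-module. The operators whose symbol $\sum a_{ij}(x)\xi_i\xi_j$ is divisible by $\sum x_i\xi_i$ form a submodule. Let $\mathcal P$ be its invariant complement, and put
\begin{equation}\label{W}
W:=\mathcal P^*.
\end{equation}
The module $W$ does not depend on $d$.

\begin{theorem}\label{cov}
Let $n\geqslant3$ and $d\geqslant d(n)$. There exist a homogeneous $\SL(E)$-equivariant polynomial map $\Phi\colon V_d\to W$, a nonzero vector $v\in E$, and a form $F_0\in V_d$ such that, for $\Lambda:=v^{d-8}S^8E$,
\begin{enumerate}[\rm(i)]
\item the restriction of $\Phi$ to every coset of $\Lambda$ is an affine map;
\item $\Phi(F_0+\Lambda)=W$.
\end{enumerate}
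Moreover, $\dim W\leqslant N_8-N_4$.
\end{theorem}

We also need the following fact. It is contained in the classification of generic stabilizers \cite{GL}, but we include a short proof.

\begin{theorem}\label{free}
For $n\geqslant3$, the action of $\PGL(E)$ on $\bP(W)$ is generically free.
\end{theorem}

Rationality is deduced from these two theorems by a general criterion.

\begin{lemma}\label{crit}
Let $\gcd(n,d)=1$, $d\geqslant2$, and let $W$ be any $\PGL(E)$-module such that the action on $\bP(W)$ is generically free. Let $\Phi\colon V_d\to W$ be a homogeneous $\SL(E)$-equivariant polynomial map. Suppose that a linear subspace $\Lambda\subset V_d$ and a form $F_0$ satisfy {\rm(i)} and {\rm(ii)} of Theorem {\rm\ref{cov}}, and that
\begin{equation}\label{dims}
\dim\Lambda\geqslant\dim W+n,\qquad N_d\geqslant\dim\Lambda+n^2.
\end{equation}
Then the conclusion of Theorem {\rm\ref{nf}} holds.
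\end{lemma}

The use of a covariant that is affine along a subspace is due to Shepherd-Barron \cite{SB}. The closest earlier work is \cite{BB}, where such covariants of ternary forms are evaluated on sums of powers, as they are here. Those covariants have degree four, and their linearity follows from a count of weights.

For fixed $d$ and growing $n$ one must expect much larger degrees, especially when $d$ is odd. Indeed, two letters that occupy the same $d$ brackets then annihilate a symbolic expression, so an invariant of degree $D$ can exist only if $D\leqslant\binom{dD/n}{d}$; compare \cite{BI}. Our $\Phi$ has degree about $N_{f(n)}$. Its linearity comes instead from a factor that vanishes to high order when two letters coincide. This factor is a symmetrized product of large interpolation determinants, modelled on Laughlin's wave function \cite{La}.

Odd degrees are reached through Glynn's solution \cite{Gl} of the Alon--Tarsi problem for Latin squares of order $p-1$. Passing from Latin squares to smaller arrays by taking powers is an idea found in \cite{Ku} and \cite{AY}. Finally, the target $\bP(W)$ detects only $\PGL(E)$. The proof of Lemma \ref{crit} compensates for this with a linear projection of $V_d$ that varies with the point of $\bP(W)$.

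Section 2 contains the proofs of Theorems \ref{cov} and \ref{free}. The remaining statements are proved in Section 3.

\vskip3mm
\noindent{\it Terminology and notation}
\vskip1mm

The sign $\approx$ denotes birational equivalence over $\kk$. A point of $\bP(W)$ is regarded as a line in $W$.

An action is \emph{generically free} if the stabilizers of all geometric points of some dense open subset are trivial. In that case some invariant dense open subset is a torsor over its quotient \cite[Thm.~4.7]{BF}.

We fix a basis $e_1,\dots,e_n$ of $E$ and write $[v_1,\dots,v_n]$ for the determinant of $n$ vectors in this basis.

Let $\Psi\colon V_e\to M$ be a homogeneous polynomial map of degree $D$ into an $\SL(E)$-module. We write $\widetilde\Psi$ for the symmetric $D$-linear map with $\widetilde\Psi(F,\dots,F)=\Psi(F)$, and call
\[
\psi(v_1,\dots,v_D):=\widetilde\Psi(v_1^e,\dots,v_D^e)
\]
the \emph{associated function} of $\Psi$. The assignment $\Psi\mapsto\psi$ is a bijection onto the symmetric polynomial maps $E^D\to M$ that are homogeneous of degree $e$ in each $v_i$. The map $\Psi$ is equivariant if and only if $\psi$ is. Multiplying associated functions adds the numbers $e$ and leaves $D$ unchanged.

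\section{Proofs of Theorems \ref{cov} and \ref{free}}

We build the associated function of $\Phi$ as a product. The next three lemmas supply its factors. The first factor takes values in $W$ and is responsible for surjectivity.

\begin{lemma}\label{theta}
Let $n\geqslant3$, and let $D$ be a positive multiple of $N_4$. There is an $\SL(E)$-equivariant symmetric polynomial map $\theta\colon E^D\to W$, homogeneous of degree $8$ in each argument, such that for $(\ell_2,\dots,\ell_D)$ in a dense open subset of $E^{D-1}$ the linear map
\begin{equation}\label{inj}
\mathcal P\to S^8E^*,\qquad P\mapsto\big(z\mapsto\theta(z,\ell_2,\dots,\ell_D)(P)\big)
\end{equation}
is injective. Moreover, $\dim W\leqslant N_8-N_4$.
\end{lemma}

\begin{proof}
1. Put $N:=N_4$ and $r:=D/N$. We regard $F\in V_8$ as a linear functional on octic forms on $E$, so that $z^8$ is evaluation at $z$. Choose a basis $c_1,\dots,c_N$ of the quartic forms on $E$, and consider the matrices
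\[
C(F):=\big(F(c_ac_b)\big),\qquad C_P(F):=\big(F(P(c_ac_b))\big),\quad P\in\mathcal P.
\]
Define $\Theta\colon V_8\to W$ by
\begin{equation}\label{Theta}
\Theta(F)(P):=(\det C(F))^r\,\tr\big(C(F)^{-1}C_P(F)\big).
\end{equation}
This is a polynomial map of degree $rN=D$. A change of the basis $(c_a)$ multiplies it by the $2r$-th power of the determinant of that change. Hence $\Theta$ is $\SL(E)$-equivariant. Let $\theta$ be its associated function.

Injectivity of \eqref{inj} is an open condition. So it suffices to verify it at one point, and we may assume that $\kk$ is algebraically closed and choose the basis $(c_a)$ freely.

\smallskip
2. Let $Q:=x_1^4+\dots+x_n^4$. Since $Q$ is irreducible, the quartics vanishing on the cone $\{Q=0\}$ are the multiples of $Q$. So there are points $p_2,\dots,p_N$ on this cone whose fourth powers are linearly independent. Choose $p_1$ with $Q(p_1)=1$, and take for $(c_a)$ the basis defined by $c_a(p_i)=\delta_{ai}$. Then $c_1=Q$.

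Let $(\ell_2,\dots,\ell_D)$ consist of $r-1$ copies of $p_1$ and $r$ copies of each of $p_2,\dots,p_N$. Up to a nonzero constant, $\theta(z,\ell_2,\dots,\ell_D)(P)$ is the coefficient of $s\,t_1^{r-1}t_2^r\cdots t_N^r$ in $\Theta(F)(P)$, where
\[
F=sz^8+t_1p_1^8+\dots+t_Np_N^8.
\]
Put $M_{ab}:=P(c_ac_b)$. The matrix $C(F)$ has entries $t_a\delta_{ab}+s\,c_a(z)c_b(z)$. Therefore, modulo $s^2$,
\begin{align*}
(\det C(F))^r&\equiv(t_1\cdots t_N)^r\Big(1+rs\sum_b\frac{c_b(z)^2}{t_b}\Big),\\
\tr\big(C(F)^{-1}C_P(F)\big)&\equiv\sum_{a,i}\frac{t_i}{t_a}M_{aa}(p_i)+s\sum_a\frac{M_{aa}(z)}{t_a}\\
&\qquad-s\sum_{a,b,i}\frac{t_i}{t_at_b}\,c_a(z)c_b(z)M_{ab}(p_i).
\end{align*}
The equality $t_i/(t_at_b)=1/t_1$ holds only if $(a,b)=(1,i)$ or $(a,b)=(i,1)$. Discarding the terms divisible by $c_1(z)=Q(z)$, we find that the required coefficient is congruent modulo $Q(z)$ to
\begin{equation}\label{coef}
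g(z)+r\sum_{i\geqslant2}c_i(z)^2g(p_i),\qquad\text{where } g:=M_{11}=P(Q^2).
\end{equation}

Suppose that \eqref{coef} is divisible by $Q$. Substituting $z=p_i$ with $i\geqslant2$ gives $(1+r)g(p_i)=0$. Hence $g$ itself is divisible by $Q$. Since
\[
P(Q^2)=2\sum a_{ij}\,\partial_iQ\,\partial_jQ+2Q\,P(Q),
\]
there is a quartic form $b$ such that
\begin{equation}\label{syz}
\sum_{i,j}a_{ij}\,x_i^3x_j^3=bQ.
\end{equation}

\smallskip
3. We deduce from \eqref{syz} that $P=0$. Put $y_i:=x_i^3$, so that $Q=\sum x_iy_i$. Call a monomial in the $x_i$ \emph{reduced} if all its exponents are at most $2$. Every polynomial can be written uniquely as a polynomial in the $y_i$ whose coefficients are linear combinations of reduced monomials. All monomials of degree at most $2$ are reduced.

Write $b=b_0+\sum b_iy_i$, where the $b_i$ with $i\geqslant1$ are linear forms and $b_0$ is a combination of reduced monomials of degree $4$. Comparing the terms of degree one in $y$ in \eqref{syz}, we see that no product $b_0x_i$ contains a reduced monomial. But $4<2n$, so every reduced monomial of degree $4$ stays reduced after multiplication by a suitable $x_i$. Hence $b_0=0$.

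Comparing the terms of degree two in $y$ now gives
\[
\sum a_{ij}\xi_i\xi_j=\Big(\sum b_i\xi_i\Big)\Big(\sum x_j\xi_j\Big)
\]
with independent variables $\xi_i$. By the definition of $\mathcal P$, this means that $P=0$.

Thus \eqref{inj} is injective even after passing to $S^8E^*/Q\,S^4E^*$. This also proves the bound on $\dim W$.
\end{proof}

The second factor allows us to change the parity of $d$.

\begin{lemma}\label{odd}
Let $p>n$ be a prime and $m:=p-1$. There is a nonzero $\SL(E)$-invariant polynomial of degree $nm$ on $V_3$.
\end{lemma}

\begin{proof}
1. We first recall Glynn's theorem \cite{Gl}: \emph{for an $m\times m$ matrix of indeterminates $x_{ai}$, the coefficient $\kappa$ of $\prod_{a,i}x_{ai}$ in $\det(x_{ai})^m$ is nonzero}.

Here is a proof. The group $\GL_m(\overline{\mathbb F}_p)$ acts on the algebra
\[
\overline{\mathbb F}_p[y_1,\dots,y_m]/(y_1^p,\dots,y_m^p).
\]
On the line spanned by $(y_1\cdots y_m)^{p-1}$ it acts by a character, and diagonal matrices show that this character is $\det^{p-1}$. So, modulo $p$, the polynomial $\det(x_{ai})^m$ is the coefficient of $(y_1\cdots y_m)^m$ in $\prod_a(\sum_ix_{ai}y_i)^m$. It follows that $\kappa\equiv(m!)^m\not\equiv0\pmod p$.

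\smallskip
2. In the exterior algebra over $\mathbb Q$ on generators $\eta_{ij}$, $1\leqslant i,j\leqslant m$, consider
\[
\omega:=\sum_{\sigma\in S_m}\eta_{\sigma(1)1}\,\eta_{\sigma(2)2}\cdots\eta_{\sigma(m)m}.
\]
For $q\leqslant m$, the monomials of $\omega^q$ correspond to sets $\Gamma$ of cells of the $m\times m$ array having $q$ cells in each row and each column. Order the factors of each term by columns and, within a column, by rows. The coefficient of the monomial corresponding to $\Gamma$ is then
\begin{equation}\label{latin}
\pm\sum_{(\sigma_1,\dots,\sigma_q)}\varepsilon_1\cdots\varepsilon_m.
\end{equation}
Here the sum is over the tuples of permutations for which the sets $\{(\sigma_a(j),j)\mid1\leqslant j\leqslant m\}$, $a=1,\dots,q$, partition $\Gamma$. The number $\varepsilon_j$ is the sign of the permutation that puts $\sigma_1(j),\dots,\sigma_q(j)$ in increasing order.

For $q=m$, the maps $\tau_j\colon a\mapsto\sigma_a(j)$ are permutations with signs $\varepsilon_j$, and the only condition on them is that all pairs $(a,\tau_j(a))$ be distinct. Thus \eqref{latin} equals $\pm\kappa$, and $\omega^m\neq0$. Since $n\leqslant m$, also $\omega^n\neq0$. Fix a set $\Gamma$ for which \eqref{latin} with $q=n$ is nonzero.

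\smallskip
3. Attach a vector variable $v_{ij}\in E$ to each of the $nm$ cells of $\Gamma$. Let $R_i$ be the determinant of the $n$ vectors in row $i$, and let $K_j$ be the determinant of the $n$ vectors in column $j$, both taken in the natural order. The invariant
\[
\prod_iR_i^2\,\prod_jK_j
\]
is cubic in each $v_{ij}$. It therefore defines an invariant multilinear form on $V_3^{nm}$. Restricting this form to the diagonal gives an invariant polynomial of degree $nm$ on $V_3$.

The value of this polynomial at $e_1^3+\dots+e_n^3$ is the sum of $\prod R_i^2\prod K_j$ over all substitutions of basis vectors for the $v_{ij}$. A substitution contributes only if each $e_a$ occurs once in each row and once in each column, and its contribution is then $\varepsilon_1\cdots\varepsilon_m$. So the value is \eqref{latin} up to sign, and is nonzero.
\end{proof}

The third factor is responsible for linearity. Let $\mathfrak d_{ij}\subset\kk[E^D]$ be the ideal of the linear subspace $\{v_i=v_j\}$.

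\begin{lemma}\label{laugh}
Let $D=N_f+s$, where $n\mid D$ and $n\leqslant s\leqslant N_f/10$. There is a nonzero symmetric $\SL(E)$-invariant polynomial $\iota$ on $E^D$, homogeneous of degree $22f$ in each argument, that belongs to $\mathfrak d_{ij}^{18}$ for all $i\neq j$.
\end{lemma}

\begin{proof}
Since $11s\leqslant D$, we can choose pairwise disjoint subsets $I_1,\dots,I_{11}$ of $\{1,\dots,D\}$, each with $s$ elements. The complement of $I_k$ has $N_f$ elements. Let $\Delta_k$ be the determinant, in the monomial basis of $V_f$, of the powers $v_i^f$ with $i\notin I_k$. It is a nonzero invariant of degree $f$ in each of these $v_i$.

The number $fN_f=n\binom{n+f-1}{f-1}$ is divisible by $n$, and hence so is $fs$. Write out the elements of $I_k$ in a fixed order $f$ times in succession, and cut the resulting sequence into consecutive groups of $n$ terms. The terms within a group are distinct because $s\geqslant n$. Let $\Pi_k$ be the product of the determinants $[v_{i_1},\dots,v_{i_n}]$ over all groups. It is a nonzero invariant of degree $f$ in each $v_i$ with $i\in I_k$.

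The product $J:=\prod_{k=1}^{11}\Delta_k\Pi_k$ has degree $11f$ in every argument. Any two distinct indices $i,j$ both lie outside $I_k$ for at least nine values of $k$, and for such $k$ we have $\Delta_k\in\mathfrak d_{ij}$. Thus $J\in\mathfrak d_{ij}^9$. Put
\[
\iota:=\sum_{\sigma\in S_D}J(v_{\sigma(1)},\dots,v_{\sigma(D)})^2.
\]
This is a sum of squares of nonzero polynomials with rational coefficients, so it is nonzero. The other properties are clear.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{cov}}]\

1. Put $f:=f(n)$. By Bertrand's postulate there is a prime $p$ with $n<p<2n$. Put $m:=p-1$ and $L:=4mN_4$. Since $n$ divides $4N_4$, the number $L$ is divisible by both $nm$ and $N_4$. Choose a multiple $D$ of $L$ with
\[
N_f+n\leqslant D<N_f+n+L.
\]
By \eqref{fn},
\[
n+L\leqslant n+8(n-1)N_4\leqslant8nN_4\leqslant N_f/10.
\]
So Lemmas \ref{theta} and \ref{laugh} apply to this $D$, and give $\theta$, $\iota$ and the bound on $\dim W$.

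Let $\alpha$ be the associated function of the $(D/nm)$-th power of the invariant in Lemma \ref{odd}. Let $\beta$ be the associated function of the $(D/n)$-th power of the discriminant on $V_2$. These are nonzero symmetric invariants on $E^D$, of degrees $3$ and $2$ respectively in each argument.

Since $d\geqslant22f+10$, we can write $d=22f+8+3a+2b$ with integers $a,b\geqslant0$. Put
\[
u:=\iota\,\alpha^a\beta^b\neq0,\qquad\varphi:=u\,\theta.
\]
Then $\varphi$ is the associated function of an $\SL(E)$-equivariant map $\Phi\colon V_d\to W$ of degree $D$.

As $\kk$ is infinite, there is a point $(v,\ell_2,\dots,\ell_D)\in E^D$ at which $u$ does not vanish and for which \eqref{inj} is injective. In particular $v\neq0$. We take this $v$ and put
\[
F_0:=\ell_2^d+\dots+\ell_D^d.
\]
The space $\Lambda$ is spanned by the elements $v^{d-i}y^i$ with $y\in E$ and $i\leqslant8$. Up to nonzero constants, these are the terms of degree at most $8$ in $y$ of $(v+y)^d$.

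\smallskip
2. All components of $\varphi$ lie in $\mathfrak d_{12}^{18}$. Hence $\varphi(v+y,v+y',v_3,\dots,v_D)$ has no terms of total degree less than $18$ in $(y,y')$. This gives
\[
\widetilde\Phi(v^{d-i}y^i,\,v^{d-j}y'^{\,j},\,v_3^d,\dots,v_D^d)=0\qquad\text{for }i,j\leqslant8.
\]
So $\widetilde\Phi$ vanishes whenever two of its arguments lie in $\Lambda$. Therefore
\begin{equation}\label{aff}
\Phi(F+\lambda)=\Phi(F)+D\,\widetilde\Phi(\lambda,F,\dots,F)\qquad(F\in V_d,\ \lambda\in\Lambda),
\end{equation}
which proves (i).

\smallskip
3. The map $\widetilde\Phi$ also vanishes whenever two of its arguments equal the same $d$-th power. So for $F=F_0$ the linear part of \eqref{aff} is
\[
\lambda\mapsto D!\,\widetilde\Phi(\lambda,\ell_2^d,\dots,\ell_D^d).
\]
Suppose that $P\in\mathcal P=W^*$ annihilates its image. Then the polynomial
\[
u(v+y,\ell_2,\dots,\ell_D)\cdot\theta(v+y,\ell_2,\dots,\ell_D)(P)
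\]
has no terms of degree at most $8$ in $y$. The first factor is nonzero at $y=0$, and the second has degree at most $8$. Hence the second factor is zero. Injectivity of \eqref{inj} now gives $P=0$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{free}}]
We may assume that $\kk$ is algebraically closed. As in \cite[Sect.~2]{Po}, we bound the fixed loci of semisimple and unipotent elements.

Let $X\subset\bP(E)\times\bP(E^*)$ be the incidence variety $\sum x_i\xi_i=0$. Let $R_j$ be the space of sections of $\mathcal O_X(j,j)$ obtained by restricting forms of bidegree $(j,j)$. Then $\dim R_1=n^2-1$, and taking symbols identifies $\mathcal P$ with $R_2$.

Let $1\neq g\in\PGL(E)$ and $c\in\kk^*$. The element $g$ acts nontrivially on $X$, so it is not a scalar on $R_1$. By Bertini's theorem there is $\rho\in R_1$ whose divisor is prime and is not preserved by $g$. If $\rho'\in R_1$ and $(g-c)(\rho\rho')=0$, then
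\[
(g\rho)(g\rho')=c\,\rho\rho',
\]
which forces $\rho'$ to be proportional to $g\rho$. Hence $g-c$ has rank at least $n^2-2$ on $R_2$. By duality, every eigenspace of a nonidentity element of $\PGL(E)$ in $W$ has codimension at least $n^2-2$.

Fix a maximal torus. Its nonidentity elements have only finitely many eigenspaces in $W$ altogether, because these are sums of weight spaces. Each of them is stable under the torus. There are also only finitely many unipotent conjugacy classes, and the fixed space of a unipotent element is stable under its centralizer, which has dimension at least $n-1$.

In either case, the translates of such a subspace sweep out a set of dimension at most
\[
\dim W-(n^2-2)+(n^2-n)<\dim W.
\]
A line with nontrivial stabilizer is fixed by a nonidentity semisimple or unipotent element, so it lies in one of these finitely many sets. The theorem follows.
\end{proof}

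\section{Proofs of Lemma \ref{crit}, Theorems \ref{rat} and \ref{nf}, and Corollary \ref{mod}}

We use the No-Name Lemma \cite{BK}, \cite{RV} in the following form. It is descent of vector bundles along a torsor, followed by trivialization over an open subset of the quotient.

\begin{lemma}[No-Name Lemma]\label{nn}
Let a linear algebraic group $S$ act generically freely on a geometrically irreducible variety $X$, and let $M$ be an $S$-module. There are an invariant dense open subset $O\subset X$ and equivariant morphisms $O\to M$ whose values at every point of $O$ form a basis of $M$. In particular, $\kk(X\times M)^S$ is purely transcendental over $\kk(X)^S$.
\end{lemma}

Taking linear combinations, we see that an equivariant morphism $O\to M$ can be given any prescribed value at a $\kk$-point of $O$.

\begin{proof}[Proof of Lemma {\rm\ref{crit}}]\

1. Since $\gcd(n,d)=1$, we have $\mu_d\cap\SL(E)=1$. This gives an exact sequence
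\begin{equation}\label{H}
1\to\SL(E)\to H\to\Gm\to1.
\end{equation}
By Hilbert's Theorem 90, every $H$-torsor over a field extension of $\kk$ is trivial, and $H\approx\SL(E)\times\Gm\approx\bA^{n^2}$.

The kernel of $H\to\PGL(E)$ is the group of scalar operators on $V_d$. In particular, $\PGL(E)$ acts on $\End(V_d)$ by conjugation. The rational map $F\mapsto\kk\Phi(F)$ from $V_d$ to $\bP(W)$ is $H$-equivariant.

\smallskip
2. We construct an equivariant family of projectors of rank $n$ on $V_d$. Choose an invariant dense open subset $O\subset\bP(W)$ on which all stabilizers in $\PGL(E)$ are trivial, and on which Lemma \ref{nn} holds for both $\End(E)$ and $\End(V_d)$. After shrinking $O$, there is an equivariant morphism $O\to\End(E)$ all of whose values have $n$ distinct eigenvalues.

For a geometric point $w$ of $O$, let $z_1,\dots,z_n$ be an eigenbasis of the value at $w$. Let $\pi_0(w)\in\End(V_d)$ be the projector that fixes $z_1^d,\dots,z_n^d$ and kills all other monomials in the $z_i$. It does not depend on the scaling or the order of the $z_i$. So it descends from the finite \'etale covering on which the eigenvalues are ordered. We obtain an equivariant morphism $\pi_0\colon O\to\End(V_d)$ defined over $\kk$.

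Choose a $\kk$-point $w_0$ of $O$. By (ii), there is $F_1\in F_0+\Lambda$ such that $\Phi(F_1)$ spans $w_0$. By (i), (ii) and \eqref{dims},
\[
\Lambda_0:=\{\lambda\in\Lambda\mid\Phi(F_1+\lambda)\in w_0\}
\]
is a linear subspace of dimension $\dim\Lambda-\dim W+1>n$. Hence there is $\gamma_0\in\GL(V_d)$ such that $\gamma_0\pi_0(w_0)\gamma_0^{-1}$ has rank $n$ on $\Lambda_0$.

Take an equivariant morphism $\gamma\colon O\to\End(V_d)$ with $\gamma(w_0)=\gamma_0$. Replace $O$ by the locus where $\gamma$ is invertible, and put $\pi:=\gamma\pi_0\gamma^{-1}$.

\smallskip
3. Let
\[
Y:=\{(w,T)\in O\times V_d\mid\pi(w)T=T\neq0\}.
\]
This is the complement of the zero section in a vector bundle of rank $n$ over $O$. So $Y$ is rational, and $\dim Y=\dim W-1+n$.

The group $H$ acts on $Y$ with trivial stabilizers, since an element fixing $w$ is a scalar and $T\neq0$. By Step 1, there is a locally closed subvariety $Y_0\subset Y$ such that the action map $H\times Y_0\to Y$ is an open embedding.

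The formula
\[
\Xi(F):=\big(w,\pi(w)F\big),\qquad w=\kk\Phi(F),
\]
defines an $H$-equivariant morphism $\Xi\colon U\to Y$. Its domain is the invariant open set $U\subset V_d$ on which $\Phi(F)\neq0$, $w\in O$ and $\pi(w)F\neq0$.

For $y=(w,T)\in Y$ and a coset $C\in V_d/\Lambda$, consider the following conditions on $F\in C$:
\begin{equation}\label{sys}
\Phi(F)\in w,\qquad\pi(w)F=T.
\end{equation}
By (i), they form a system of $\dim Y$ affine linear equations. Call the pair $(y,C)$ \emph{regular} if the linear part
\[
\Lambda\to W/w\ \oplus\ \pi(w)V_d
\]
of this system is surjective. Regularity is an open condition. Over the regular pairs, the solutions of \eqref{sys} form an affine bundle of rank $\dim\Lambda-\dim Y$. A solution with $\Phi(F)\neq0$ lies in $U$ and satisfies $\Xi(F)=y$.

Let $U'$ be the open set of those $F\in U$ for which $(\Xi(F),F+\Lambda)$ is regular. By (ii) and the choice of $\gamma_0$, it contains $F_1+\lambda$ for general $\lambda\in\Lambda_0$. Thus $U'\neq\varnothing$. Applying the preceding paragraph to the fixed coset $C=F_1+\Lambda$, we also see that $\Xi$ is dominant.

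\smallskip
4. Put $Z:=\Xi^{-1}(Y_0)$. The action map identifies $H\times Z$ with the nonempty open subset $\Xi^{-1}(H\cdot Y_0)$ of $V_d$. In particular, $Z$ is a geometrically irreducible variety of dimension $N_d-n^2$.

This open subset has a $\kk$-point in $U'$. So, after replacing $Y_0$ by its translate under a suitable element of $H(\kk)$, we may assume that $Z\cap U'\neq\varnothing$.

Let $B$ be the nonempty open set of regular pairs in $Y_0\times V_d/\Lambda$, and let $\mathcal Z\to B$ be the affine bundle of solutions of \eqref{sys}. The map $F\mapsto(\Xi(F),F)$ identifies $Z\cap U'$ with the open subset $\{\Phi(F)\neq0\}$ of $\mathcal Z$. Consequently,
\[
Z\approx Y_0\times(V_d/\Lambda)\times\bA^{\dim\Lambda-\dim Y}\approx Y_0\times\bA^{N_d-\dim Y}.
\]
By \eqref{dims}, we have $N_d-\dim Y\geqslant n^2$. Since
\[
Y_0\times\bA^{n^2}\approx Y_0\times H\approx Y
\]
is rational, so is $Z$. Thus some dense open subset of $Z$ is isomorphic to an open subset $A$ of $\bA^{N_d-n^2}$. This isomorphism gives the required morphism $\nu$.
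\end{proof}

\begin{proof}[Proofs of Theorems {\rm\ref{rat}} and {\rm\ref{nf}}]
We apply Lemma \ref{crit} to the module \eqref{W} and the data provided by Theorem \ref{cov}. Generic freeness is Theorem \ref{free}. Further,
\[
\dim\Lambda=N_8\geqslant\dim W+N_4\geqslant\dim W+n.
\]
If $v'\in E$ is not proportional to $v$, then $v'^{\,d-8}S^8E\cap\Lambda=0$ because $d>16$. Hence $N_d-\dim\Lambda\geqslant N_8\geqslant n^2$. So \eqref{dims} holds, and Theorem \ref{nf} follows.

Theorem \ref{nf} gives $\kk(V_d)^G=\kk(V_d)^H\cong\kk(A)$, which is the first claim of Theorem \ref{rat}.

It remains to bound $d(n)$. When $n$ is replaced by $n+1$, the ratio $N_f/(nN_4)$ is multiplied by
\[
\frac{n(n+f)}{(n+1)(n+4)}.
\]
This factor is at least $1$ for $n\geqslant4$ and $f\geqslant6$. For $n=4$ we have
\[
N_{39}=11480\geqslant11200=80\cdot4\cdot N_4.
\]
So $f(n)\leqslant39$ and $d(n)\leqslant868$ for all $n\geqslant4$. For $n=2391$ we have
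\[
N_6/N_4=(n+4)(n+5)/30\geqslant80n.
\]
So $f(n)\leqslant6$ and $d(n)\leqslant142$ for all $n\geqslant2391$.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{mod}}]
By Theorem \ref{nf} and \eqref{H}, the group $\SL(E)$ acts generically freely on $V_d$, with field of invariants $\kk(\Gm\times A)$. The same holds for $V_d^*$, as one sees by replacing $E$ with $E^*$. Applying Lemma \ref{nn} to a complementary submodule of $M$ gives (i).

Both modules in (ii) are $H$-modules containing $V_d$ as a direct summand. So (ii) follows in the same way from Theorem \ref{nf} and Lemma \ref{nn}.
\end{proof}

\end{document}
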